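\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\ds}{\,\mathrm{d}S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}

\title[On the growth of eigenvalue multiplicities]{On the growth of Dirichlet
eigenvalue multiplicities\\ in smooth planar domains}
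\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast the multiplicities of the Dirichlet eigenvalues of a single
planar domain can grow. We construct a bounded star-shaped domain with
$C^\infty$ boundary whose $k$-th eigenvalue has multiplicity at least
$k^{1/50}$ for infinitely many $k$. To our knowledge, the planar examples known
so far have subpolynomial multiplicities, and no smooth one was known to have
unbounded multiplicities. The proof reverses the mechanism by which a small
local perturbation splits a multiple eigenvalue. We produce large isolated
clusters of almost equal eigenvalues, and we make them coincide by prescribing
the bilinear form that governs their variation.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Multiple eigenvalues of the Laplacian are fragile. They disappear under generic
deformations of the domain or of the metric \cite{Mi,Uh}, and they also split
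when a small hole is removed, see \cite{Fl} for Dirichlet and \cite{FLO} for
Neumann conditions. Large multiplicities are usually explained by a symmetry or
by an arithmetic coincidence, and it is a classical problem to decide how large
they can be. We refer to \cite{BH,LMP} for accounts of the subject.

Let $m_k(\Omega)$ denote the multiplicity of the $k$-th Dirichlet eigenvalue of
a bounded connected open set $\Omega\subset\R^2$. When $k$ is fixed and $\Omega$
varies, the problem is now solved. After the linear bounds of
\cite{Na,HMN,BH}, Chen, Long and Zhang \cite{CLZ} proved that
$m_k(\Omega)\le k$ for $k\ge3$, with equality for a perforated disk. Their
examples, like the earlier constructions of Colin de Verdi\`ere
\cite{CdV86,CdV87}, control a finite part of the spectrum, and the domain
changes with $k$.

Much less is known when $\Omega$ is fixed and $k\to\infty$. If $\partial\Omega$
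is smooth, the remainder estimate in Weyl's law \cite{Se} gives
\begin{equation}\label{eq:upper}
m_k(\Omega)=O(k^{1/2}).
\end{equation}
Among closed surfaces this order is attained by the round sphere. The planar
examples are very far from it. The disk has $m_k\le2$. The square has unbounded
multiplicities, but they count representations as sums of two squares and are
at most $k^{C/\log\log k}$; see \cite{FP} for rectangles. The results of
Shnirel'man \cite{Sh} concern eigenvalues that are extremely close, rather than
equal. This leaves open whether the multiplicities of a planar domain can grow
like a power of $k$. For smooth boundaries it was not even known, as far as we
are aware, whether they can be unbounded. In the present paper we answer both
questions in the affirmative.

\subsection{Main Results}
Let $\Omega_0\subset\R^2$ be a bounded convex open set with $C^\infty$ boundary,
symmetric under $(x,y)\mapsto(x,-y)$, and such that
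\[
\Omega_0\cap\{|x|<1\}=(-1,1)^2.
\]
Let $\cX$ be the Banach space of functions $f\in C^2(\R)$ that vanish outside
$[-\frac12,\frac12]$. For small $f\in\cX$ we set
\[
\Omega_f:=\{(x,(1-f(x))s)\colon (x,s)\in\Omega_0\}.
\]
Thus the two flat walls of $\Omega_0$ are replaced by the graphs
$y=\pm(1-f(x))$.

\begin{theorem}\label{thm:main}
For every integer $r\ge2$ and every $\delta>0$ there exists
$f\in\cX\cap C^\infty(\R)$ such that $\norm{f}_{C^r}\le\delta$ and
\[
m_k(\Omega_f)\ge k^{1/50}\quad\text{for infinitely many }k.
\]
\end{theorem}

For small $\delta$ the domain $\Omega_f$ is strictly star-shaped. Together with
\eqref{eq:upper}, this gives the following.

\begin{corollary}
There is a bounded, simply connected domain $\Omega\subset\R^2$ with $C^\infty$
boundary such that
\[
\frac1{50}\le\limsup_{k\to\infty}\frac{\log m_k(\Omega)}{\log k}\le\frac12 .
\]
\end{corollary}

We have not tried to optimize the exponent $1/50$, and we do not determine the
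best one. The domain is neither convex nor real-analytic.

\subsection{Strategy of Proof}
One step of our proof resembles the method of Felli, Liverani and Ognibene \cite{FLO}.
Using the Lemma on small eigenvalues of \cite{CdV86}, they reduce the effect of
a small hole on a multiple eigenvalue to a bilinear form on the eigenspace,
computed from the eigenfunctions at the centre of the hole. They obtain
splitting by showing that this form cannot be scalar for all positions of the
centre. We use a similar reduction in the opposite direction. If the forms
attached to the different positions span all symmetric forms, with quantitative
bounds, then a superposition of local perturbations can cancel a small
splitting that is already present. To keep the domain smooth and simply
connected, we use dents of the boundary instead of holes.

Let $\cU\subset\cX$ be a small open ball centred at $0$, fixed in
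Section~\ref{sec:prelim}. For $f\in\cU$, let $\cE(f,\lambda)$ be the space of
Dirichlet eigenfunctions of $\Omega_f$ with eigenvalue $\lambda$ that are odd in
$y$. The form attached to a dent $\beta\in\cX$ is
\begin{equation}\label{eq:form}
\cB_\beta(u,v):=2\int_\R\beta(x)\,\partial_\nu u(x)\,\partial_\nu v(x)\dx,
\end{equation}
where the normal derivatives are taken at the point $(x,1-f(x))$.

Let $f\in\cU$ be smooth, let $\Sigma$ be a finite set of numbers $\lambda$ with
$\cE(f,\lambda)\ne\{0\}$, and let $I\subset(-\frac12,\frac12)$ be a nonempty
open interval. We call $(f,\Sigma,I)$ \emph{admissible} if $f=0$ on $I$ and the
map
\begin{equation}\label{eq:adm}
\beta\longmapsto\big(\cB_\beta|_{\cE(f,\lambda)}\big)_{\lambda\in\Sigma}
\in\bigoplus_{\lambda\in\Sigma}\Sym\big(\cE(f,\lambda)\big),
\end{equation}
restricted to the smooth $\beta\in\cX$ that vanish on $I$, is onto. This is the
transversality condition of Arnold \cite{Ar} and Colin de Verdi\`ere
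\cite{CdV88}. Theorem~\ref{thm:main} follows by iterating the next result.

\begin{theorem}\label{thm:step}
Let $(f_0,\Sigma,I)$ be admissible, $r\ge2$ and $\delta>0$. There are
arbitrarily large $\Lambda_*$ for which one can find an admissible triple
$(f_1,\Sigma\cup\{\Lambda_*\},I_1)$ such that $\norm{f_1-f_0}_{C^r}\le\delta$,
\[
\dim\cE(f_1,\lambda)=\dim\cE(f_0,\lambda)\ \text{ for }\lambda\in\Sigma,
\qquad\text{and}\qquad
\dim\cE(f_1,\Lambda_*)\ge\Lambda_*^{1/47}.
\]
\end{theorem}

The proof of Theorem~\ref{thm:step} has three parts. First, we bend the walls
over $I$ very slightly, so as to trap $T$ quasimodes whose quasi-eigenvalues
agree up to an arbitrarily high power of $T^{-1}$. These are bouncing ball
modes, as in \cite{BB}. Choosing the Taylor coefficients of the wall so that
their frequencies are equally spaced is in the spirit of Treschev's formal
linearization of billiards \cite{Tr}. Second, we move all other eigenvalues away
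from this cluster by averaging over a monotone deformation, an idea that goes
back to Wegner \cite{We} and was used for billiards by Hassell \cite{Ha}. Third,
we merge the cluster by means of the forms \eqref{eq:form}. The last
perturbation oscillates rapidly. It is nevertheless small in $C^r$, because the
splitting it has to cancel is so small.

\subsection{Notation}
\begin{itemize}
\item $\langle\cdot,\cdot\rangle$ and $\norm{\cdot}$ are the $L^2$ product and
norm; for matrices and bilinear forms, $\norm{\cdot}$ is the operator norm.
\item $\Sym(\cE)$ is the space of symmetric bilinear forms on $\cE$.
\item $C$ and $c$ are positive constants, and $A\asymp B$ means $cB\le A\le CB$.
From Section~\ref{sec:quasi} on, constants may depend on the data of
Theorem~\ref{thm:step}, but not on the large parameter $T$.
\end{itemize}

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} contains the finite-dimensional reduction and the
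correction that preserves the multiplicities already obtained. In
Section~\ref{sec:quasi} we construct the quasimodes and show that any symmetric
form on their span can be prescribed. Section~\ref{sec:isolation} isolates the
cluster. Theorems~\ref{thm:step} and \ref{thm:main} are proved in
Section~\ref{sec:merging}.

\section{Preliminaries}\label{sec:prelim}

\noindent
Let $f\in\cX$ be small and $a:=1-f$. The unitary map
$(U_fu)(x,s):=\sqrt{a(x)}\,u(x,a(x)s)$ transforms the Dirichlet Laplacian of
$\Omega_f$ into
\[
H(f):=-\Big(\partial_x-\frac{a'}{a}\big(s\partial_s+\tfrac12\big)\Big)^2
-\frac1{a^2}\,\partial_s^2\quad\text{on }\Omega_0 .
\]
We let $H(f)$ act on the space $\mathcal H$ of real $L^2$ functions that are odd
in $s$. Its domain is $\cD:=\mathcal H\cap H^2\cap H^1_0$, with the $H^2$ norm.
We identify $u$ with $U_fu$ when no confusion can arise.

We fix $\cU=\{\norm f_{C^2}<\delta_0\}$, with $\delta_0\le\frac12$ so small that
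the following holds. The map $f\mapsto H(f)\in\mathcal L(\cD,\mathcal H)$ is
analytic on $\cU$, with bounded first and second derivatives, and
\begin{equation}\label{eq:basic}
\norm u_{\cD}\le C\norm{H(f)u},\qquad
(z-z_0)\cdot\nu\ge\tfrac12\quad\text{for }z\in\partial\Omega_f,\
z_0\in[-\tfrac12,\tfrac12]\times\{0\}.
\end{equation}
All the domains $\Omega_f$ lie in a fixed rectangle of height $3$. Hence they
have at most $C\lambda$ Dirichlet eigenvalues in $[0,\lambda]$, and the
eigenvalues of $H(f)$ exceed $1$. If $u$ is a normalized eigenfunction with
eigenvalue $\lambda$, Rellich's identity reads
\begin{equation}\label{eq:rellich}
\int_{\partial\Omega_f}(z-z_0)\cdot\nu\,|\partial_\nu u|^2\ds=2\lambda .
\end{equation}
We need Hadamard's formula for functions that are not exact eigenfunctions.

\begin{lemma}\label{lem:hadamard}
Let $f\in\cU$ and $\beta\in\cX$ be smooth, and let
$u,v\in C^\infty(\overline{\Omega_f})$ be odd and vanish on $\partial\Omega_f$.
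Set $A:=-\frac\beta a(y\partial_y+\frac12)$. Then, for every $\lambda\in\R$,
\[
\langle H'(f)[\beta]u,v\rangle=\cB_\beta(u,v)
+\langle(\Delta+\lambda)u,Av\rangle+\langle Au,(\Delta+\lambda)v\rangle .
\]
\end{lemma}

\begin{proof}
The derivative of $U_f$ in the direction $\beta$ is $U_fA$, so $H'(f)[\beta]$
corresponds to $\Delta A-A\Delta$. Since $v$ vanishes on the boundary,
$\langle Aw,v\rangle=-\langle w,Av\rangle$ for all smooth $w$. Green's formula
gives
\[
\langle\Delta Au,v\rangle=\langle Au,\Delta v\rangle
-\int_{\partial\Omega_f}Au\,\partial_\nu v\ds ,
\]
and $Au\ds=-\beta\,\partial_\nu u\dx$ on each of the two walls. Adding
$\lambda(\langle u,Av\rangle+\langle Au,v\rangle)=0$, we obtain the claim.
\end{proof}

The next lemma is the classical Schur complement. It is an exact counterpart of
the Lemma on small eigenvalues, and we record the dependence on the spectral
gap.

\begin{lemma}\label{lem:schur}
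Let $f_*\in\cU$, $\lambda\ge1$ and $0<\gamma\le1$. Let $\cE$ be the spectral
subspace of $H(f_*)$ for $[\lambda-\gamma,\lambda+\gamma]$. For $f\in\cU$ with
$\norm{f-f_*}_{C^2}<c\gamma\lambda^{-2}$ there are an injective linear map
$L(f)\colon\cE\to\cD$ and a form $S(f)\in\Sym(\cE)$, both analytic in $f$, with
the following properties.
\begin{enumerate}
\item[\rm(i)] $L(f_*)$ is the inclusion, and
$S(f)(u,v)=\langle(H(f)-\lambda)L(f)u,L(f)v\rangle$.
\item[\rm(ii)] If $S(f)=0$, then $\ker(H(f)-\lambda)=L(f)\cE$.
\item[\rm(iii)] $S'(f)[\beta](u,v)=\langle H'(f)[\beta]L(f)u,L(f)v\rangle$.
\item[\rm(iv)] $\norm{S'(f)[\beta]-S'(f_*)[\beta]}\le
C\lambda^3\gamma^{-1}\norm{f-f_*}_{C^2}\norm\beta_{C^2}$.
\end{enumerate}
The constants depend only on $\Omega_0$.
\end{lemma}

\begin{proof}
Let $\Pi^\perp$ be the orthogonal projection onto $\cE^\perp$. By
\eqref{eq:basic}, the inverse of $H(f_*)-\lambda$ on $\cE^\perp$ has norm at
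most $C\lambda/\gamma$ as a map into $\cD$. By a Neumann series, the same is
true for the inverse $G(f)$ of $\Pi^\perp(H(f)-\lambda)$ on $\cE^\perp\cap\cD$.
Set
\[
L(f)u:=u-G(f)\Pi^\perp(H(f)-H(f_*))u .
\]
This is the unique $w\in u+(\cE^\perp\cap\cD)$ with $(H(f)-\lambda)w\in\cE$.
Define $S$ by (i). Then $S(f)(u,v)=\langle(H(f)-\lambda)L(f)u,v\rangle$, and
(ii) follows. The derivative of $L$ takes values in $\cE^\perp$, which gives
(iii). Finally, for a unit vector $u\in\cE$ we have $\norm u_\cD\le C\lambda$
and $\norm{L(f)u-u}_\cD\le C\lambda^2\gamma^{-1}\norm{f-f_*}_{C^2}$. Inserting
these bounds in (iii) proves (iv).
\end{proof}

From now on we fix an admissible triple $(f_0,\Sigma,I)$ and an integer $r\ge2$.
We translate the $x$-axis so that $I$ is centred at the origin. By
\eqref{eq:basic}, $z\cdot\nu\ge\frac12$ on $\partial\Omega_f$ in the new
coordinates.

\begin{lemma}\label{lem:retune}
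There exist $\ell>0$ with $[-4\ell,4\ell]\subset I$, a finite-dimensional space
$\cV\subset\cX$ of smooth functions vanishing on $I$, a ball $\cU_1\subset\cX$
centred at $0$, and an analytic map $R\colon\cU_1\to\cV$, with $R(0)=0$ and
bounded first and second derivatives, such that
\[
F(b):=f_0+b+R(b)
\]
belongs to $\cU$ and satisfies the following, for all smooth $b\in\cU_1$ and
$\beta\in\cX$.
\begin{enumerate}
\item[\rm(i)] $\dim\cE(F(b),\lambda)=\dim\cE(f_0,\lambda)$ for all
$\lambda\in\Sigma$.
\item[\rm(ii)] For $f=F(b)$, the map \eqref{eq:adm} is bijective on $\cV$ and
vanishes at $F'(b)[\beta]$.
\item[\rm(iii)] If $\beta$ is supported in $[-3\ell,3\ell]$, then
$\norm{R'(b)[\beta]}_{L^\infty}\le\frac18\norm\beta_{L^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Sigma=\emptyset$, take $R=0$. Otherwise apply Lemma~\ref{lem:schur} at
$f_0$ to each $\lambda\in\Sigma$, with $\gamma$ so small that
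$\cE=\cE(f_0,\lambda)$. Let $S_0$ be the direct sum of the resulting maps. Then
$S_0(f_0)=0$. At any smooth zero $f$ of $S_0$, Lemmas~\ref{lem:hadamard} and
\ref{lem:schur} identify $S_0'(f)$ with the map \eqref{eq:adm}, through the
isomorphisms $L(f)$. By admissibility we may choose $\cV$ on which $S_0'(f_0)$
is bijective. The implicit function theorem gives $R$ with $S_0(F(b))=0$. This
proves (i) and (ii), and shows that
\[
R'(b)[\beta]=-\big(S_0'(F(b))|_{\cV}\big)^{-1}S_0'(F(b))[\beta].
\]
For $\beta$ as in (iii), the right-hand side is bounded by
\[
C\norm\beta_{L^\infty}\max_u\int_{-3\ell}^{3\ell}
|\partial_\nu(L(F(b))u)|^2\dx,
\]
where $u$ runs over orthonormal bases of the spaces $\cE(f_0,\lambda)$. By the
trace theorem, these normal derivatives depend continuously on $b$ in $L^2$.
Thus (iii) holds if $\ell$ and $\cU_1$ are small.
\end{proof}

\section{Resonant quasimodes}\label{sec:quasi}

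\noindent
Let $T$ be a large integer and $Q:=2T^{11}$. Choose an even integer $p_0$ such
that $\sigma:=(p_0+\frac12)/Q$ satisfies $|\sigma-1/\sqrt2|\le1/Q$, and set
\[
n_0:=\Big\lceil\frac{2Q^2T}{\pi^2\ell^2}\Big\rceil,\quad
\omega:=\pi(n_0+\sigma),\quad \Lambda:=\omega^2,\quad
\e:=\frac\pi Q,\quad h:=\frac1{\e\omega},\quad \mu:=\frac{\e^2}h .
\]
Then
\begin{equation}\label{eq:orders}
\mu\asymp T^{-10},\quad \e\asymp T^{-11},\quad h\asymp T^{-12},\quad
\omega\asymp T^{23},\quad \Lambda\asymp T^{46}.
\end{equation}
Let $D:=h\partial_x$. The harmonic oscillator $K:=\frac12(x^2-D^2)$ has the
simple eigenvalues $h(p+\frac12)$, $p\ge0$. For $0\le t\le T$ let $\psi_t$ be a
normalized real eigenfunction with $p=p_0+Qt$. It is an even function, and its
eigenvalue
\[
E_t=hQ(t+\sigma)\asymp(t+1)/T
\]
satisfies the resonance condition
\begin{equation}\label{eq:resonance}
\omega-\frac\e hE_t=\pi(n_0-t).
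\end{equation}
We also set $\xi_t:=\sqrt{2E_t}$, $w:=T^{-39/8}$, and
\[
\rho_i:=\sqrt{2hQ(T-1+\sigma+i/8)},\qquad i=0,\dots,8 .
\]
The points $\rho_0=\xi_{T-1}$ and $\rho_8=\xi_T$ are two consecutive turning
points. We have $\rho_i\to\ell$ and $\rho_{i+1}-\rho_i\asymp T^{-1}$. A
\emph{cutoff between $\rho_i$ and $\rho_{i+1}$} is a smooth even function $\chi$,
nonincreasing in $|x|$, equal to $1$ for $|x|\le\rho_i$ and to $0$ for
$|x|\ge\rho_{i+1}$, with $|\chi^{(j)}|\le C_jT^j$.

\begin{proposition}\label{prop:quasi}
Fix an integer $J\ge1$. For large $T$ there is a polynomial $\phi$, whose degree
and coefficients are bounded independently of $T$, with the following property.
Let
\[
a_0(x):=1-\tfrac12\e^2x^2-\e^4\phi(x).
\]
There are smooth real functions $\Phi_0,\dots,\Phi_{T-1}$ on
$\{|x|\le3\ell,\ |y|\le a_0(x)\}$, odd in $y$ and vanishing for $|y|=a_0(x)$ and
for $|x|\ge\rho_2$, such that
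\begin{enumerate}
\item[\rm(i)] $\norm{(\Delta+\Lambda)\Phi_t}\le C\Lambda^{-J}$;
\item[\rm(ii)] $\langle\Phi_t,\Phi_{t'}\rangle=\delta_{tt'}+O(\mu)$;
\item[\rm(iii)] $\partial_\nu\Phi_t(x)=c_t\big(\cos(\xi_tx/h)+O(T^{-17/8})\big)$
for $|x|\le w$, with constants $|c_t|\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\psi=\psi_t$ and $E=E_t$, and divide the proof into four steps.

\smallskip\noindent\textbf{Step 1:} an algebraic decomposition. Treat $h$ and
$E$ as indeterminates, and let $\cA$ be the algebra generated over $\R[h,E]$ by
$x$ and $D$, with the relation $Dx-xD=h$. When $h$ and $E$ are given their
values, the elements of $\cA$ are real differential operators, and the left
ideal $\cA(K-E)$ annihilates $\psi$. The map $\ad:=h^{-1}[K,\cdot\,]$ is a
derivation of $\cA$. We claim that
\begin{equation}\label{eq:homological}
\cA=\ad\cA+\R[x,h]+\cA(K-E).
\end{equation}
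It is essential that $E$ does not occur in the second summand.

Since $GE^j-GK^j\in\cA(K-E)$, it suffices to treat elements that do not contain
$E$. Let $A_\pm:=x\mp D$, so that $\ad A_\pm=\pm A_\pm$. Such elements are
combinations over $\R[h]$ of the monomials $A_+^iA_-^l$, on which $\ad$ acts as
multiplication by $i-l$. The monomials with $i\ne l$ therefore lie in $\ad\cA$.
Moreover, $(2x)^{2l}=(A_++A_-)^{2l}$ equals $\binom{2l}{l}A_+^lA_-^l$ plus a
combination of monomials that have unequal exponents or lower degree. Induction
on $l$ proves \eqref{eq:homological}.

\smallskip\noindent\textbf{Step 2:} the equation and the boundary condition. Let
$W:=\frac12x^2-E$ and $\eta:=\omega(1+\e^2W)$. Since $h\e\omega=1$, for any
function $v(x,y)$ we have
\[
h^2e^{-iy\eta}(\Delta+\Lambda)(e^{iy\eta}v)
=(D+i\e yx)^2v+h^2\partial_y^2v+\frac{2ih}\e(1+\e^2W)\partial_yv-(2W+\e^2W^2)v .
\]
Take $v=P\psi$, where $P$ is a polynomial in $y$ with coefficients in
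$\cA\otimes\mathbb C$. We use $D^2-2W=-2(K-E)$ and
$(K-E)P\psi=h(\ad P)\psi$. Writing $\iota:=i\e$, we get
\begin{equation}\label{eq:conj}
(\Delta+\Lambda)(e^{iy\eta}P\psi)=2i\omega\,e^{iy\eta}(\mathcal LP)\psi,
\end{equation}
where
\[
\mathcal LP:=(1+\mu hW)\partial_yP+\iota\ad P-\frac{\iota h}2\partial_y^2P
+\frac\mu2\,y(xD+Dx)P+\frac{\iota\mu}2(y^2x^2+W^2)P .
\]
On the upper wall $y=a_0=1-\frac12\mu hx^2-\mu^2h^2\phi$, condition
\eqref{eq:resonance} gives
\begin{equation}\label{eq:phase}
a_0\eta=\pi(n_0-t)-\e\mu\Theta,\qquad
\Theta:=\phi+\tfrac12x^2W+\mu hW\phi .
\end{equation}
Hence $e^{ia_0\eta}=(-1)^{n_0-t}e^{-\iota\mu\Theta}$.

\smallskip\noindent\textbf{Step 3:} the formal solution. Treat also $\iota$ and
$\mu$ as indeterminates, and consider series
\[
P_0=1+\sum_{j\ge1}\mu^jZ_j,\quad Z_j\in\cA,\qquad
\phi=\sum_{j\ge1}\mu^{j-1}\phi_j,\quad \phi_j\in\R[x,h].
\]
Every term of $\mathcal L-\partial_y$ contains a factor $\iota$ or $\mu$. By
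recursion on the total degree, there is a unique $P\in\cA[y][[\iota,\mu]]$ with
$\mathcal LP=0$ and $P|_{y=0}=P_0$. The substitution
$(y,\iota)\mapsto(-y,-\iota)$ changes the sign of $\mathcal L$, so it leaves $P$
unchanged. Also $P|_{\mu=0}=1$.

Writing the powers of $y$ on the left, expand
\[
e^{-\iota\mu\Theta}P|_{y=a_0}=\sum_{l,j\ge0}\iota^l\mu^jC_{lj},\qquad
\mathcal G:=\sum_{l\text{ odd},\ j\ge0}(-\mu h)^{(l-1)/2}\mu^jC_{lj}\in\cA[[\mu]].
\]
Since $\iota^2=-\mu h$ for the actual values of the parameters, $\e\mathcal G$
is formally the imaginary part of the first series. The constant term of
$\mathcal G$ is zero. For $j\ge1$, the coefficient of $\mu^j$ in $\mathcal G$ is
\[
-\ad Z_j-\phi_j+G_j,
\]
where $G_j\in\cA$ depends only on $Z_i$ and $\phi_i$ with $i<j$. Indeed, $Z_j$
first contributes to $P$ through $\mu^j(Z_j-\iota y\ad Z_j+O(\iota^2))$. The
polynomial $\phi_j$ contributes $-\iota\mu^j\phi_j$ through the exponential, and
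it enters $a_0$ only at order $\mu^{j+1}$. By \eqref{eq:homological}, we can
choose $Z_j$ and $\phi_j$ inductively so that all the coefficients of
$\mathcal G$ belong to $\cA(K-E)$.

\smallskip\noindent\textbf{Step 4:} truncation and estimates. Let $N:=5(J+1)$.
We keep only the terms $j\le N$ in $P_0$ and $\phi$, and only the terms of total
degree at most $2N+1$ in $(\iota,\mu)$ in the corresponding $P$. This does not
affect the coefficients of $\mathcal G$ up to order $\mu^N$. We then give all
parameters their values. Note that $\phi$ does not depend on $t$. With a cutoff
$\chi_1$ between $\rho_1$ and $\rho_2$, we set
\[
u_t:=\im(e^{iy\eta}P\psi),\qquad d_t(x):=u_t(x,a_0(x)),\qquad
\Phi_t:=\chi_1(x)\Big(u_t-\frac y{a_0}\,d_t\Big).
\]
Since $P(-y)=\overline{P(y)}$, the function $\Phi_t$ is odd in $y$. It vanishes
where required.

Call \emph{tame} a sum $\sum_{i\le C}g_i(x,y)D^i\psi$ whose coefficients are
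bounded in $C^2$, uniformly in $T$ and $t$. Tame functions are bounded in $L^2$,
because $E,h\le1$ imply $\norm{D^i\psi}\le C_i$. By Step 3, Taylor's formula for
the exponential, and $\e\le\mu$, the functions
\[
\mu^{-N-1}(\mathcal LP)\psi,\qquad \mu^{-N-1}d_t,\qquad
\mu^{-1}(P\psi-\psi),\qquad (\partial_yP)\psi
\]
are tame.

For $|x|\ge\frac12(\rho_0+\rho_1)$ we have $\psi''=h^{-2}(x^2-2E)\psi$ with
$x^2-2E\ge c/T$. By comparison, $\psi$ decays there at the exponential rate
$ch^{-1}T^{-1/2}$, and $\norm\psi_{L^\infty}^2\le C/h$. Thus $\psi$ and its
derivatives are $O(T^{-j})$ in $L^2(\{|x|\ge\rho_1\})$ for every $j$, and the
errors due to $\chi_1$ are negligible. From \eqref{eq:conj} and
$h^{-2}\le\Lambda$ we obtain
$\norm{(\Delta+\Lambda)\Phi_t}\le C\Lambda\mu^{N+1}$, which gives (i).

By \eqref{eq:phase}, $\Phi_t=\sin(\pi(n_0-t)y/a_0)\psi_t+O(\mu)$ in $L^2$. The
sines are mutually orthogonal in $y$, and (ii) follows.

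To prove (iii), we use $\psi'(0)=0$ and Duhamel's formula
\[
\psi(x)=\psi(0)\cos\frac{\xi_tx}h
+\frac1{h\xi_t}\int_0^x\sin\frac{\xi_t(x-x')}h\;x'^2\psi(x')\dx'.
\]
Here $w^3/(h\xi_t)\le CT^{-17/8}$. Hence, for $|x|\le w$,
\[
\psi(x)=\psi(0)\big(\cos(\xi_tx/h)+O(T^{-17/8})\big),\qquad
|D^i\psi(x)|\le C_i|\psi(0)| ,
\]
where the second bound follows by differentiating the formula once and then
using the equation. On the wall,
\[
\partial_\nu\Phi_t=\sqrt{1+a_0'^2}\,\partial_y\Phi_t
=(-1)^{n_0-t}\omega\Big(\psi+O(\mu)\sum_{i\le C}|D^i\psi|\Big).
\]
Finally, with $p=p_0+Qt$ we have
$\psi(0)^2=(\pi h)^{-1/2}2^{-p}\binom p{p/2}\asymp(hp)^{-1/2}\ge c$. So (iii)
holds with $c_t=(-1)^{n_0-t}\omega\psi(0)$.
\end{proof}

The choice of $\sigma$ ensures that the products of the normal derivatives
oscillate at well separated frequencies.

\begin{lemma}\label{lem:separation}
Let $t_1,\dots,t_4\in\{0,\dots,T-1\}$. For any choice of signs, either the terms
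of $\xi_{t_1}\pm\xi_{t_2}\pm\xi_{t_3}\pm\xi_{t_4}$ cancel in pairs, or this sum
has modulus at least $cT^{-7}$.
\end{lemma}

\begin{proof}
We have $\xi_t=\sqrt{2hQ}\,\sqrt{t+\sigma}$ and $hQ\asymp T^{-1}$. Consider the
product over the eight choices of signs
\[
\mathcal N(\varsigma):=\prod\big(\sqrt{t_1+\varsigma}\pm\sqrt{t_2+\varsigma}
\pm\sqrt{t_3+\varsigma}\pm\sqrt{t_4+\varsigma}\big).
\]
It is even in each square root, so it is a polynomial in $\varsigma$ with
integer coefficients. As $\varsigma\to\infty$, five factors are
$O(\varsigma^{1/2})$, and the other three are
$\frac12\varsigma^{-1/2}(t_1\pm t_2\pm t_3\pm t_4)+O(\varsigma^{-3/2})$. Hence
$\mathcal N(\varsigma)=N_0+N_1\varsigma$ with $|N_1|\le CT^3$.

Suppose that $\mathcal N\not\equiv0$. Then $|2N_0^2-N_1^2|\ge1$, whence
$|N_0+N_1/\sqrt2|\ge cT^{-3}$. Since $|\sigma-1/\sqrt2|\le T^{-11}$, also
$|\mathcal N(\sigma)|\ge cT^{-3}$. Each factor of $\mathcal N(\sigma)$ has
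modulus at most $4\sqrt T$, so each has modulus at least $cT^{-13/2}$. This
gives the claim.

If $\mathcal N\equiv0$, one of the factors vanishes identically. The functions
$\sqrt{t+\varsigma}$ with distinct $t$ are linearly independent, so the $t_i$
are equal in pairs. A sum that does not cancel is then of the form $\pm2\xi_t$,
$\pm2(\xi_t+\xi_{t'})$, or $2(\xi_t-\xi_{t'})$ with $t\ne t'$. Its modulus is at
least $c/T$.
\end{proof}

\begin{proposition}\label{prop:onto}
For large $T$ there is a linear map $M\mapsto\beta(M)\in C_c^\infty(-w,w)$,
defined on real symmetric $T\times T$ matrices, such that
\[
\cB_{\beta(M)}(\Phi_t,\Phi_{t'})=M_{tt'},\qquad
\norm{\beta(M)}_{C^2}\le C\Lambda\norm M,\qquad
\norm{\beta(M)}_{C^r}\le C\Lambda^r\norm M .
\]
\end{proposition}

\begin{proof}
Fix $\varrho\in C_c^\infty(-1,1)$ with integral $1$, and let
$\widehat\varrho(\zeta):=\int\varrho(x)\cos(\zeta x)\dx$. For $t_1\le t_2$ set
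\[
\beta_{t_1t_2}(x):=w^{-1}\varrho(x/w)\cos\big((\xi_{t_1}+\xi_{t_2})x/h\big).
\]
By Proposition~\ref{prop:quasi}(iii), for $t_3\le t_4$,
\[
\frac{2\,\cB_{\beta_{t_1t_2}}(\Phi_{t_3},\Phi_{t_4})}{c_{t_3}c_{t_4}}
=\sum_{\pm,\pm}\widehat\varrho\Big(\frac wh
(\xi_{t_1}+\xi_{t_2}\pm\xi_{t_3}\pm\xi_{t_4})\Big)+O(T^{-17/8}).
\]
Cancellation in pairs occurs only when both signs are negative and
$(t_1,t_2)=(t_3,t_4)$. In all other cases, Lemma~\ref{lem:separation} shows that
the argument of $\widehat\varrho$ has modulus at least $cT^{1/8}$, and
$\widehat\varrho$ decays rapidly. The left-hand sides thus form a square matrix
of size at most $T^2$, whose entries differ from those of the identity by
$O(T^{-17/8})$. This matrix has a bounded inverse on $\ell^\infty$. Since
$|c_t|\ge1$, we can take for $\beta(M)$ a combination of the $\beta_{t_1t_2}$
with coefficients $O(\norm M)$. Then
$\norm{\beta(M)}_{C^j}\le C_jT^2w^{-1}h^{-j}\norm M\le C_jT^{7+12j}\norm M$, and
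the bounds follow from \eqref{eq:orders}.
\end{proof}

\section{Isolation of the cluster}\label{sec:isolation}

\noindent
We apply Proposition~\ref{prop:quasi} with $J:=r+20$, and we set
\[
\tau_0:=\Lambda^{-r},\qquad \gamma:=\Lambda^{-r-8}.
\]
The quasimodes produce $T$ eigenvalues very close to $\Lambda$, but other
eigenvalues could be equally close. To remove them, we slightly dilate the part
of the domain that carries the quasimodes.

Fix $\chi_0\in C_c^\infty(-3\ell,3\ell)$ with $\chi_0=1$ on $[-2\ell,2\ell]$,
and let $\chi$ be a cutoff between $\rho_3$ and $\rho_4$. For
$\tau\in[0,\tau_0]$ define
\[
a_\tau(x):=e^\tau a_0(e^{-\tau}x),\qquad
b_\tau:=\chi_0(1-a_0)-\chi(a_\tau-a_0),\qquad
\Omega^\tau:=\Omega_{F(b_\tau)} .
\]
These are well defined for large $T$, because
\begin{equation}\label{eq:bsmall}
\norm{b_\tau}_{C^r}\le C(\e^2+\tau_0T^r)\to0\quad\text{as }T\to\infty .
\end{equation}
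For $|x|\le2\ell$, the upper wall of $\Omega^\tau$ is the graph of
\begin{equation}\label{eq:profile}
a=(1-\chi)a_0+\chi a_\tau,\qquad\text{and}\qquad
\norm{a-1+\tfrac12\e^2x^2}_{C^2([-2\ell,2\ell])}\le C\e^4 .
\end{equation}
Let $\Gamma^\tau:=\partial\Omega^\tau\cap\{|x|\ge\rho_4\}$. The following two
lemmas hold for large $T$, uniformly in $\tau$. The first says that an
eigenfunction with small flux through $\Gamma^\tau$ is concentrated near the
origin.

\begin{lemma}\label{lem:mass}
Let $u$ be a normalized Dirichlet eigenfunction of $\Omega^\tau$ with eigenvalue
$\lambda$. If $|\lambda-\Lambda|\le1$ and
$\norm{\partial_\nu u}_{L^2(\Gamma^\tau)}\le\Lambda^{-3}$, then
$\norm u_{L^2(\{|x|\ge\rho_5\})}\le C\Lambda^{-2}$.
\end{lemma}

\begin{proof}
Extend $u$ by zero, so that $(\Delta+\lambda)u=-\partial_\nu u\ds$ in $\R^2$.
Let $\widehat u(x,\zeta)$ be the unitary Fourier transform of $u$ in $y$. For
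each $\zeta$, it has compact support in $x$ and solves
\[
\partial_x^2\widehat u+(\lambda-\zeta^2)\widehat u=\mathsf m_\zeta .
\]
The measure $\mathsf m_\zeta$ has total variation at most $C\omega$, by
\eqref{eq:basic} and \eqref{eq:rellich}. Its total variation on
$\{|x|\ge\rho_4\}$ is at most $C\Lambda^{-3}$. Fix $x\ge\rho_5$; the case
$x\le-\rho_5$ is analogous.

If $\zeta^2\le\lambda$, we integrate the equation from the right and obtain
$|\widehat u(x,\zeta)|\le C\Lambda^{-3}$. If
$\kappa^2:=\zeta^2-\lambda\ge\omega$, then
$\widehat u=-(2\kappa)^{-1}e^{-\kappa|\cdot|}*\mathsf m_\zeta$, and so
\[
|\widehat u(x,\zeta)|\le C\kappa^{-1}\big(\Lambda^{-3}
+\omega e^{-c\sqrt\omega/T}\big)\le C\kappa^{-1}\Lambda^{-3}.
\]
These two ranges contribute at most $C\omega\Lambda^{-6}$ to
$\int|\widehat u(x,\zeta)|^2\,\mathrm d\zeta=\norm{u(x,\cdot)}^2$.

The remaining set $\{\lambda<\zeta^2<\lambda+\omega\}$ has measure at most
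$\omega/\sqrt\lambda\le1.01$. Since $u(x,\cdot)$ is supported in an interval of
length $3$, we have $|\widehat u(x,\zeta)|^2\le\frac3{2\pi}\norm{u(x,\cdot)}^2$.
So this set contributes at most $\frac12\norm{u(x,\cdot)}^2$. Therefore
$\norm{u(x,\cdot)}^2\le C\omega\Lambda^{-6}$, and we integrate in $x$.
\end{proof}

The second lemma says that there is room for only $T$ concentrated modes.

\begin{lemma}\label{lem:dimension}
Let $\mathcal Y\subset H^2\cap H^1_0(\Omega^\tau)$ be a linear space of odd
functions such that
\[
\norm{(\Delta+\Lambda)u}\le\norm u,\qquad
\norm u_{L^2(\{|x|\ge\rho_5\})}\le\Lambda^{-1}\norm u
\quad\text{for all }u\in\mathcal Y .
\]
Then $\dim\mathcal Y\le T$.
\end{lemma}

\begin{proof}
Let $u\in\mathcal Y$ with $\norm u=1$. Then $\norm{\nabla u}\le C\omega$ and
$\norm u_{H^2}\le C\Lambda$. For $|x|\le2\ell$ we use the coordinates
\[
s:=\frac y{a(x)},\qquad X:=x+\e^2\Big(\frac{x^3}6-\frac{xs^2}2\Big),
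\]
which are $O(\e^2)$-close to $(y,x)$ in $C^2$. By \eqref{eq:profile}, up to
errors $O(\e^4)$,
\[
|\nabla X|^2=1+\e^2(X^2-s^2),\qquad |\nabla s|^2=1+\e^2X^2,\qquad
\nabla X\cdot\nabla s=0 .
\]
Multiply $(\Delta+\Lambda)u$ by $-\frac12h^2(1-\e^2(X^2-s^2))$, and recall that
$h^2\e^2\Lambda=1$. We find that
\[
\norm{(K-B)u}\le Ch^2(\e^4\Lambda+\e^2\omega+1)\le C\e^2,\qquad
B:=\frac{h^2}2(1+\e^2s^2)(\partial_s^2+\Lambda),
\]
where $K$ now acts in the variable $X$ and the norm is taken over
$|X|\le\rho_7$.

Let $v:=\chi_2(X)u$, with $\chi_2$ a cutoff between $\rho_6$ and $\rho_7$. The
hypotheses and Caccioppoli's inequality give
$\norm{\nabla u}\le C\Lambda^{-1/2}$ on the support of $\chi_2'(X)$. Hence, in
$L^2(\R\times(0,1))$,
\begin{equation}\label{eq:v}
\norm{(K-B)v}\le C\e^2,\qquad \norm v\ge c .
\end{equation}

With Dirichlet conditions, $B$ is self-adjoint in
$L^2((0,1),(1+\e^2s^2)^{-1}\mathrm ds)$. Let $e_1>e_2>\dots$ be its eigenvalues
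and $\varphi_n$ an orthonormal basis of eigenfunctions. Its Rayleigh quotient is
that of $\frac{h^2}2(\partial_s^2+\Lambda)$ multiplied by a number in
$[1,1+\e^2]$. By the min--max principle,
\[
e_n=\theta_n\frac{h^2}2(\Lambda-\pi^2n^2),\qquad 1\le\theta_n\le1+\e^2 .
\]
Thus $e_n<0$ for $n>n_0$. Since $T/\omega\asymp\e^2$, we also have
$e_{n_0-t}=E_t+O(\e^2)$ for $0\le t\le T$.

Write $v=\sum_nv_n(X)\varphi_n(s)$ and $q_n:=(K-e_n)v_n$. If
$\dim\mathcal Y>T$, we can choose $u$ so that
$\langle v_{n_0-t},\psi_t\rangle=0$ for $t=0,\dots,T-1$. We claim that then
\begin{equation}\label{eq:channel}
\norm{v_n}\le CT^{3/2}h^{-1}\norm{q_n}\quad\text{for all }n\ge1 .
\end{equation}
For $n>n_0$ this follows from $K\ge h/2$. For $n=n_0-t$ with $0\le t<T$, it
holds because the other eigenvalues of $K$ are at distance at least $h$ from
$E_t$, while $\e^2=\mu h=o(h)$.

For $n\le n_0-T$, the function $V:=e_n-\frac12X^2$ satisfies $V\ge c/T$ on
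$[-\rho_7,\rho_7]$, which contains the support of $v_n$. The energy
$\mathsf e:=h^2v_n'^2+2Vv_n^2$ vanishes at $-\rho_7$, and
$\mathsf e'=-4q_nv_n'+2V'v_n^2$. Therefore
\[
|(\sqrt{\mathsf e})'|\le\frac{2|q_n|}h+\frac{|V'|}{2V}\sqrt{\mathsf e},\qquad
\exp\int_{-\rho_7}^{\rho_7}\frac{|V'|}{2V}=\frac{V(0)}{V(\rho_7)}\le CT .
\]
Gronwall's lemma gives $\sqrt{\mathsf e}\le CTh^{-1}\norm{q_n}$. Since
$v_n^2\le CT\mathsf e$, this proves \eqref{eq:channel}.

Summing the squares in \eqref{eq:channel} and using the first bound in
\eqref{eq:v}, we get $\norm v\le CT^{3/2}\mu$, which tends to $0$. This
contradicts the second bound in \eqref{eq:v}.
\end{proof}

\begin{proposition}\label{prop:isolate}
For large $T$ there exists $\tau\in[0,\tau_0]$ such that $H(F(b_\tau))$ has at
most $T$ eigenvalues, counted with multiplicity, in
$[e^{-2\tau}\Lambda-\gamma,\,e^{-2\tau}\Lambda+\gamma]$.
\end{proposition}

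\begin{proof}
The family $\tau\mapsto H(F(b_\tau))$ is analytic and self-adjoint, with fixed
domain and compact resolvent. By \cite[Theorem VII.3.9]{Ka}, it has a complete
orthonormal system of eigenfunctions $u_j(\tau)$ that depend analytically on
$\tau\in[0,\tau_0]$, as do their eigenvalues. We write these eigenvalues as
$e^{-2\tau}\vartheta_j(\tau)$. Let $\dot f:=\partial_\tau F(b_\tau)$. By
Lemma~\ref{lem:hadamard} and \eqref{eq:rellich},
\[
\vartheta_j'=e^{2\tau}\int_{\partial\Omega^\tau}g\,|\partial_\nu u_j|^2\ds,
\qquad g:=z\cdot\nu+\frac{\dot f}{\sqrt{1+a'^2}},\qquad a=1-F(b_\tau).
\]
For $|x|\le\rho_4$ we have $\dot f=-\chi\,(a_\tau-xa_\tau')$. So, by
\eqref{eq:profile},
\[
\sqrt{1+a'^2}\;g=a-xa'+\dot f=(1-\chi)(a_0-xa_0')-x\chi'\,(a_\tau-a_0)\ge0,
\]
because $a_0-xa_0'>0$, $x\chi'\le0$ and $a_\tau\ge a_0$. For $|x|\ge\rho_4$ we
have $\dot f=R'(b_\tau)[\partial_\tau b_\tau]$. Since
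$|\partial_\tau b_\tau|\le2$, Lemma~\ref{lem:retune}(iii) gives
$|\dot f|\le\frac14$ there, and hence $g\ge\frac14$. Consequently
\begin{equation}\label{eq:monotone}
\vartheta_j'\ge\tfrac14\norm{\partial_\nu u_j}^2_{L^2(\Gamma^\tau)} .
\end{equation}

Call $\tau$ \emph{bad for $j$} if $|\vartheta_j(\tau)-\Lambda|\le2\gamma$ and
$\norm{\partial_\nu u_j}_{L^2(\Gamma^\tau)}>\Lambda^{-3}$. By
\eqref{eq:monotone}, $\vartheta_j$ is nondecreasing, and the values that are bad
for $j$ form a set of measure at most $16\gamma\Lambda^6$. This set is empty
unless $\vartheta_j(0)\le\Lambda+1$, which holds for at most $C\Lambda$ indices.
As $C\gamma\Lambda^7<\tau_0$, some $\tau\in[0,\tau_0]$ is bad for no $j$.

For this $\tau$, let $\mathcal Y$ be the span of the $u_j$ whose eigenvalues lie
in the interval of the statement. These eigenvalues are within distance $1$ of
$\Lambda$, and $|\vartheta_j-\Lambda|\le2\gamma$. So Lemma~\ref{lem:mass}
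applies to each of these $u_j$. There are at most $C\Lambda$ of them, and by the
Cauchy--Schwarz inequality every $u\in\mathcal Y$ satisfies
$\norm u_{L^2(\{|x|\ge\rho_5\})}\le C\Lambda^{-3/2}\norm u$. We conclude by
Lemma~\ref{lem:dimension}.
\end{proof}

\section{Merging of the cluster}\label{sec:merging}

\noindent
We can now turn the cluster into a single eigenvalue.

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $T$ be large and let $\tau$ be given by Proposition~\ref{prop:isolate}. Set
\[
b_*:=b_\tau,\qquad f_*:=F(b_*),\qquad \Lambda_*:=e^{-2\tau}\Lambda .
\]
We replace $\Phi_t(z)$ by $e^{-\tau}\Phi_t(e^{-\tau}z)$ and $\beta(M)(x)$ by
$e^{3\tau}\beta(M)(e^{-\tau}x)$, keeping the same names. The new $\Phi_t$ are
supported in $\{|x|\le\rho_3\}$, where the walls of $\Omega_{f_*}$ are
$y=\pm a_\tau(x)$. So they belong to the domain of $H(f_*)$. By scaling, they
satisfy Proposition~\ref{prop:quasi}(i)--(ii) with $\Lambda_*$ in place of
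$\Lambda$, as well as the identity and the bounds of
Proposition~\ref{prop:onto}.

\smallskip\noindent\textbf{Step 1:} the cluster has dimension $T$. Let $\cE$ be
the spectral subspace of $H(f_*)$ for $[\Lambda_*-\gamma,\Lambda_*+\gamma]$, and
let $\Pi$ be the orthogonal projection onto it. By the spectral theorem and
\eqref{eq:basic},
\begin{equation}\label{eq:close}
\norm{\Phi_t-\Pi\Phi_t}_\cD\le C\Lambda\gamma^{-1}\Lambda^{-J}=C\Lambda^{-11}.
\end{equation}
The Gram matrix of the $\Pi\Phi_t$ therefore differs from the identity by
$O(T\mu)=o(1)$ in norm. Since $\dim\cE\le T$, these functions form a basis of
$\cE$. We identify forms on $\cE$ with their matrices in this basis, which
changes norms by a bounded factor.

\smallskip\noindent\textbf{Step 2:} solution of the reduced equation. Let $S$ be
the map given by Lemma~\ref{lem:schur} for $f_*$, $\Lambda_*$ and $\gamma$. For
symmetric matrices $M$ with $\norm M\le2\Lambda^{1-J}$, set
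\[
\mathcal F(M):=S\big(F(b_*+\beta(M))\big).
\]
This is well defined, because
\begin{equation}\label{eq:dist}
\norm{F(b_*+\beta(M))-f_*}_{C^2}\le C\Lambda^{2-J}=o(\gamma\Lambda^{-2}).
\end{equation}
The entries of $\mathcal F(0)$ are
$\langle\Pi(H(f_*)-\Lambda_*)\Phi_t,\Phi_{t'}\rangle=O(\Lambda^{-J})$. Hence
$\norm{\mathcal F(0)}\le\Lambda^{1-J}$.

Let $M'$ be a symmetric matrix and
$\widetilde\beta:=\beta(M')+R'(b_*)[\beta(M')]$, so that
$\norm{\widetilde\beta}_{C^2}\le C\Lambda\norm{M'}$. We use in turn
Lemma~\ref{lem:schur}(iii), estimate \eqref{eq:close} with
$\norm{\Phi_t}_\cD\le C\Lambda$, and Lemma~\ref{lem:hadamard}:
\begin{align*}
\big(\mathcal F'(0)[M']\big)_{tt'}
&=\langle H'(f_*)[\widetilde\beta]\Pi\Phi_t,\Pi\Phi_{t'}\rangle\\
&=\langle H'(f_*)[\widetilde\beta]\Phi_t,\Phi_{t'}\rangle+O(\Lambda^{-9}\norm{M'})
=\cB_{\widetilde\beta}(\Phi_t,\Phi_{t'})+O(\Lambda^{-9}\norm{M'}).
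\end{align*}
The functions in $\cV$ vanish on $I$, so they do not contribute to the last
form. By Proposition~\ref{prop:onto} this form equals $M'_{tt'}$. Thus
$\norm{\mathcal F'(0)-\mathrm{Id}}\le\Lambda^{-8}$. Moreover,
Lemma~\ref{lem:schur}(iv), \eqref{eq:dist} and the bound on $R''$ give
\[
\norm{\mathcal F'(M)-\mathcal F'(0)}
\le C\Lambda^3\gamma^{-1}\cdot\Lambda^{2-J}\cdot\Lambda=C\Lambda^{-6}.
\]
It follows that $M\mapsto M-\mathcal F(M)$ has Lipschitz constant at most
$\frac12$ on the ball $\{\norm M\le2\Lambda^{1-J}\}$, and maps this ball into
itself. Its fixed point $M_*$ satisfies $\mathcal F(M_*)=0$, and
$\mathcal F'(M_*)$ is invertible.

\smallskip\noindent\textbf{Step 3:} conclusion. Let $b_1:=b_*+\beta(M_*)$ and
$f_1:=F(b_1)$. By Lemma~\ref{lem:schur}(ii) and \eqref{eq:orders},
\[
\dim\cE(f_1,\Lambda_*)=T\ge\Lambda_*^{1/47},
\]
and $\Lambda_*\to\infty$ as $T\to\infty$. The multiplicities of the elements of
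$\Sigma$ are unchanged, by Lemma~\ref{lem:retune}(i). We have
$\norm{\beta(M_*)}_{C^r}\le C\Lambda^{r+1-J}\to0$. Together with
\eqref{eq:bsmall} and the finite dimension of $\cV$, this gives
$\norm{f_1-f_0}_{C^r}\to0$.

It remains to check admissibility. Let $I_1:=(3\ell,4\ell)$. The function $f_1$,
the elements of $\cV$ and the functions $F'(b_1)[\beta(M')]$ all vanish on
$I_1$. Consider the map \eqref{eq:adm} for $f_1$ and $\Sigma\cup\{\Lambda_*\}$.
By Lemma~\ref{lem:retune}(ii), its components indexed by $\Sigma$ are jointly
onto on $\cV$, and they vanish on the functions $F'(b_1)[\beta(M')]$. On the
latter functions, the component indexed by $\Lambda_*$ is identified with
$\mathcal F'(M_*)[M']$ by Lemmas~\ref{lem:hadamard} and \ref{lem:schur}, so it
is onto. Hence the whole map is onto, and $(f_1,\Sigma\cup\{\Lambda_*\},I_1)$ is
admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
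We may assume that $\delta<\delta_0$. We start from the admissible triple
$(0,\emptyset,(-\frac12,\frac12))$ and apply Theorem~\ref{thm:step} repeatedly.
This gives smooth functions $f_j\in\cU$, with $f_0=0$, and numbers
$\Lambda_j\to\infty$ and $T_j\ge\Lambda_j^{1/47}$, such that
\[
\norm{f_j-f_{j-1}}_{C^{r+j}}\le2^{-j}\delta,\qquad
\dim\cE(f_j,\Lambda_i)=T_i\quad\text{for all }1\le i\le j .
\]
The sequence $f_j$ converges in $C^\infty$ to some $f\in\cX$ with
$\norm f_{C^r}\le\delta$.

Fix $i$, and choose an orthonormal basis of $\ker(H(f_j)-\Lambda_i)$ for each
$j\ge i$. By \eqref{eq:basic} these bases are bounded in $\cD$. Along a
subsequence they converge, weakly in $\cD$ and strongly in $L^2$, to $T_i$
orthonormal elements of $\ker(H(f)-\Lambda_i)$. So $\Lambda_i$ is a Dirichlet
eigenvalue of $\Omega_f$ of multiplicity at least $T_i$. Let $k_i$ be its first
index. Then $k_i\to\infty$ and $k_i\le C\Lambda_i$, whence
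\[
m_{k_i}(\Omega_f)\ge\Lambda_i^{1/47}\ge k_i^{1/50}
\]
for all large $i$.
\end{proof}

\begin{thebibliography}{CdV88}

\bibitem[Ar]{Ar} V.~I. Arnol'd, \emph{Modes and quasimodes}, Funct. Anal. Appl.
\textbf{6} (1972), 94--101.

\bibitem[BB]{BB} V.~M. Babi\v c and V.~S. Buldyrev, \emph{Short-Wavelength
Diffraction Theory}, Springer, 1991.

\bibitem[BH]{BH} P. B\'erard and B. Helffer, \emph{Upper bounds on eigenvalue
multiplicities for spheres and plane domains revisited}, Mem. Eur. Math. Soc.,
to appear; arXiv:2202.06587.

\bibitem[CLZ]{CLZ} Z. Chen, C.-G. Long and S. Zhang, \emph{Sharp universal bound
on the multiplicity of Dirichlet, Neumann, and Robin eigenvalues on bounded
plane domains}, arXiv:2611.39408.

\bibitem[CdV86]{CdV86} Y. Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de la
premi\`ere valeur propre non nulle du laplacien}, Comment. Math. Helv.
\textbf{61} (1986), 254--270.

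\bibitem[CdV87]{CdV87} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens
dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{20} (1987), 599--615.

\bibitem[CdV88]{CdV88} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de
transversalit\'e d'Arnold}, Comment. Math. Helv. \textbf{63} (1988), 184--193.

\bibitem[FLO]{FLO} V. Felli, L. Liverani and R. Ognibene, \emph{On the splitting
of Neumann eigenvalues in perforated domains}, arXiv:2601.13129.

\bibitem[Fl]{Fl} M. Flucher, \emph{Approximation of Dirichlet eigenvalues on
domains with small holes}, J. Math. Anal. Appl. \textbf{193} (1995), 169--199.

\bibitem[FP]{FP} S. Fu and A. Pendleton, \emph{Multiplicities of eigenvalues and
quadratic representations of integers}, arXiv:2603.14748.

\bibitem[Ha]{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique
ergodic}, Ann. of Math. (2) \textbf{171} (2010), 605--618.

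\bibitem[HMN]{HMN} T. Hoffmann-Ostenhof, P.~W. Michor and N. Nadirashvili,
\emph{Bounds on the multiplicity of eigenvalues for fixed membranes}, Geom.
Funct. Anal. \textbf{9} (1999), 1169--1188.

\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators},
2nd ed., Springer, 1976.

\bibitem[LMP]{LMP} M. Levitin, D. Mangoubi and I. Polterovich, \emph{Topics in
Spectral Geometry}, Grad. Stud. Math. 237, Amer. Math. Soc., 2023.

\bibitem[Mi]{Mi} A.~M. Micheletti, \emph{Perturbazione dello spettro
dell'operatore di Laplace, in relazione ad una variazione del campo}, Ann.
Scuola Norm. Sup. Pisa (3) \textbf{26} (1972), 151--169.

\bibitem[Na]{Na} N.~S. Nadirashvili, \emph{Multiple eigenvalues of the Laplace
operator}, Math. USSR-Sb. \textbf{61} (1988), 225--238.

\bibitem[Se]{Se} R. Seeley, \emph{An estimate near the boundary for the spectral
function of the Laplace operator}, Amer. J. Math. \textbf{102} (1980), 869--902.

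\bibitem[Sh]{Sh} A.~I. Shnirel'man, \emph{The asymptotic multiplicity of the
spectrum of the Laplace operator}, Uspekhi Mat. Nauk \textbf{30} (1975), no.~4,
265--266.

\bibitem[Tr]{Tr} D. Treschev, \emph{Billiard map and rigid rotation}, Phys. D
\textbf{255} (2013), 31--34.

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions},
Amer. J. Math. \textbf{98} (1976), 1059--1078.

\bibitem[We]{We} F. Wegner, \emph{Bounds on the density of states in disordered
systems}, Z. Phys. B \textbf{44} (1981), 9--15.

\end{thebibliography}

\end{document}
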